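\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\co}{\colon\thinspace}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\m}{{\mathfrak m}}

\title[Simple surfaces need not minimize genus]{Simple surfaces in $\mathbf{4}$-manifolds\\ need not minimize genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Let $X$ be a closed oriented simply-connected $4$-manifold, and let $x\in H_2(X)$ be a non-zero class of divisibility $d$. The classical bounds on the genus $g$ of a surface representing $x$ are the inequalities
\begin{equation} \label{bound}
b_2(X)+2g\ \geq\ |\sigma_j|, \qquad \sigma_j=\sigma(X)-\frac{2j(d-j)}{d^2}\, x\cdot x, \qquad 0\leq j<d.
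\end{equation}
They go back to Rokhlin \cite{R} and Hsiang--Szczarba \cite{HS}, and they hold for every surface when $e^{2\pi ij/d}$ has prime power order. For the other values of $j$ they are known for {\em simple} surfaces, that is, for surfaces whose complement has abelian fundamental group. Lee and Wilczy\'nski proved the converse in the topological category \cite{LW1}, \cite{LW2} (see also \cite{HK}): simple surfaces exist whenever (\ref{bound}) and the Kervaire--Milnor congruence allow them.

The largest of the numbers $|\sigma_j|$ occurs at $j=0$ or at $j=\lfloor d/2\rfloor$, so all surfaces satisfy (\ref{bound}) if $d$ is even or a prime power. For the remaining divisibilities $d=15,21,33,\ldots$ it has been open, as far as we know, whether (\ref{bound}) holds in general, and hence whether the minimal genus is always attained by a simple surface. We show that the answer is negative for each such $d$. Manifolds are topological, and surfaces are closed, connected, oriented and locally flat.

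\begin{theorem} \label{existence} \sl
Let $d>1$ be odd and not a prime power. There is a constant $c=c(d)$ with the following property. Let $X$ be a closed oriented simply-connected $4$-manifold and $x\in H_2(X)$ a class of divisibility $d$. Suppose that integers $g\geq 0$, $r\geq 1$ satisfy
\begin{align*}
b_2(X)&\geq|\sigma(X)|+cr, \\
b_2(X)+2g&\geq|\sigma_j|+cr \quad\text{for } 0<j<d,\ \gcd(j,d)>1,\\
b_2(X)+2g&\geq|\sigma_j|-2r \quad\text{for } 0<j<d,\ \gcd(j,d)=1.
\end{align*}
If $g=0$ and $x$ is characteristic, suppose also that the Kirby--Siebenmann invariant of $X$ is $(\sigma(X)-x\cdot x)/8$ mod $2$. Then $x$ is represented by a surface of genus $g$.
\end{theorem}

The last inequality is weaker than (\ref{bound}), and it applies to the critical values $j=(d\pm1)/2$. This has the following consequences.

\begin{theorem} \label{gap} \sl
Let $d$ and $c$ be as above, and let $r\geq 1$.

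{\rm (a)} If $b_2(X)\geq|\sigma(X)|+cr$, then every class $x\in H_2(X)$ of divisibility $d$ with $|x\cdot x|$ sufficiently large is represented by a surface whose genus is $r$ less than the minimal genus of a simple surface in this class.

{\rm (b)} There is a class of divisibility $d$ in a connected sum of copies of $S^2\times S^2$ which is represented by a sphere, although every simple surface representing it has genus at least $r$.
\end{theorem}

In (b) the number of summands is a constant multiple of $r$, so (\ref{bound}) fails by a fixed proportion of $b_2(X)$.

Here is the plan of the proof of theorem \ref{existence}. There is a simple surface $\Sigma$ of genus $g$ in $X\,\sharp^r\, (S^2\times S^2)$, and the task is to remove $r$ hyperbolic pairs from its complement. This cannot be done while the complement has cyclic fundamental group, since the intersection form twisted by a character of order $d$ may be definite. The hypotheses do provide many classes $e_i$, with duals, whose self-intersections vanish at all characters of smaller order. We cut the complement along $3$-manifolds so that these classes lie, $k$ at a time, in $r$ disjoint pieces; the number $k$ depends only on $d$. In each piece a neighborhood of a meridian of $\Sigma$ is replaced by a fixed manifold $D$ with virtually nilpotent fundamental group. This raises $b_2$ by $2k-2$, and it supplies $k$ null-homologous classes $y_i$ whose self-intersections cancel those of the $e_i$. The classes $e_i+y_i$ can be embedded inside the piece, and surgery on them lowers $b_2$ by $2k$.

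The scheme is taken from Krushkal and Lee \cite{KL}. They stabilize a $4$-manifold, cut it along $3$-manifolds, and replace the surgery kernel by homologous but non-homotopic classes lying in a piece where the disk embedding theorem is available. Their piece is simply-connected, while ours are virtually nilpotent. The cutting matters here for the same reason as in \cite{KL}. For $r\geq2$ the complement of the final surface has a non-abelian free subgroup in its fundamental group, and disk embedding for such groups is false according to the recent preprint \cite{O}, which we do not use. The special role of prime powers is familiar from the work of Casson and Gordon \cite{CG}, whose bounds hold at characters of arbitrary order for ribbon knots, but are proved only at prime power orders for slice knots. In high dimensions the freedom at the other orders was exploited by Cappell and Ruberman \cite{CR} to construct homology cobordisms of lens spaces.

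\medskip

\noindent
{\bf Remark.} These results do not determine the minimal genus, which lies between the prime power bound and the bound of theorem \ref{existence}. They say nothing about ${\mathbb{CP}}^2$, since $X$ has to be sufficiently indefinite, and nothing about smooth surfaces.

\medskip

We fix notation and recall the two geometric theorems on which the proof rests. Let $C=\langle t\mid t^d\rangle$ and $R=\Z[C]$, with the involution $\bar t=t^{-1}$. A character of $C$ is {\em primitive} if it has order $d$. Let $\e=\bar\e\in\Q[C]$ be the idempotent which equals $1$ at the primitive characters and $0$ at the others. Then $\e\,\Q[C]=\Q(\zeta)$, where $\zeta=e^{2\pi i/d}$. Since $d$ is not a prime power, $1-\zeta$ is a unit in $\Z[\zeta]$. Equivariant intersection and self-intersection numbers are denoted by $\lambda$ and $\mu$, with $\lambda$ linear in the first variable. A class in $\pi_2$ is {\em even} if $w_2$ vanishes on it.

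\medskip

\noindent
{\em Simple surfaces} \cite{LW1}, \cite{LW2}. Let $d$ be odd and $b_2(X)\geq|\sigma(X)|+4$. Then $x$ is represented by a simple surface of genus $g$ if and only if (\ref{bound}) holds for all $j$ and, when $g=0$ and $x$ is characteristic, the congruence in theorem \ref{existence} holds. The exterior $E$ of such a surface has $\pi_1(E)=C$, with $t$ a meridian. For $0<j<d$, its intersection form twisted by $t\mapsto\zeta^j$ is non-singular, of rank $b_2(X)+2g$ and signature $\sigma_j$.

\medskip

\noindent
{\em The embedding theorem} \cite[\S 5.1]{FQ}, \cite{PRT}. Let $W$ be a compact connected oriented $4$-manifold with virtually nilpotent fundamental group. Let $\{A_i\}$ be immersed spheres, or immersed disks with disjoint embedded boundaries in $\partial W$, with $\mu(A_i)=0$ and $\lambda(A_i,A_j)=0$ for $i\neq j$. Suppose there are even classes $B_j\in\pi_2(W)$ with $\lambda(A_i,B_j)=\delta_{ij}$. Then the $A_i$ are homotopic, relative to the boundary, to disjoint locally flat embeddings which have geometrically dual immersed spheres.

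\medskip

Three lemmas precede the proofs of the theorems. The first two construct the manifold $D$, and the third produces the classes $e_i$.

\begin{lemma} \label{group} \sl
There is a group $\Gamma=\Pi\rtimes C$, with $\Pi$ finitely generated and nilpotent, such that:

{\rm (1)} $\Gamma$ is normally generated by $t$;

{\rm (2)} $H_1(\Gamma;\Q(\zeta))$ has dimension one over $\Q(\zeta)$, and $H_2(\Gamma;\Q(\zeta))=0$;

{\rm (3)} some power of the kernel of $\Q[\Gamma]\to\Q[C]\to\Q(\zeta)$ is contained in the two-sided ideal $J\subset\Q[\Gamma]$ generated by $1-\e$.
\end{lemma}

\noindent
{\em Proof.}
Let $L$ be the free Lie algebra over $\Q$ on the vector space $\Q(\zeta)$. Multiplication by $\zeta$ extends to an action of $C$ on $L$. Let $I\subset[L,L]$ be the ideal generated by $(1-\e)L$, and set $\n=L/I$. Every eigenvalue of $t$ on $\n$ is a primitive $d$-th root of unity, so an element of prime order in $C$ fixes no non-zero vector. A Lie algebra with such an automorphism is nilpotent, by Higman's theorem \cite{Hi}. In particular $\n$ is finite-dimensional. Let $\Pi\subset\exp\n$ be generated by the exponentials of a finite $C$-invariant spanning set of $\n$.

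Intersecting $\Pi$ with the exponentials of the lower central series of $\n$ gives a finite $C$-invariant central series $\Pi=\Pi_1\supset\Pi_2\supset\cdots$. Each $\Pi_i/\Pi_{i+1}$ is a finitely generated torsion-free $\Z[\zeta]$-module, so $1-t$ acts on it surjectively. By descending induction, each $\Pi_i$ lies in the normal closure of $t$. This proves (1).

There is a natural isomorphism $H_*(\Pi;\Q)\cong H_*(\n)$, see \cite{N}, \cite{P}. We have $H_1(\n)=\Q(\zeta)$, while $H_2(\n)=I/[L,I]$ is a quotient of $(1-\e)L$. Since $C$ is finite, $H_i(\Gamma;\Q(\zeta))$ is the space of coinvariants of $H_i(\Pi;\Q)\otimes\Q(\zeta)$, and (2) follows.

For (3), let $A=\Pi_i/\Pi_{i+1}$, and let $J'$ be the ideal generated by $1-\e$ in $\CC[\Gamma/\Pi_{i+1}]$. We claim that $J'$ contains a power of the augmentation ideal of $\CC[A]$. By the Nullstellensatz it suffices to show that a character $\chi\co A\to\CC^*$ which annihilates $J'\cap\CC[A]$ is trivial. Let $a\in C$ have prime order $p$. Then $1+a+\cdots+a^{p-1}$ is a multiple of $1-\e$. Multiplying it on the right by arbitrary $z_0,\ldots,z_{p-1}\in A$ gives
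\[ \sum_{s=0}^{p-1}(a^sz_ja^{-s})\,a^s\in J', \qquad j=0,\ldots,p-1. \]
The coefficients lie in the commutative ring $\CC[A]$, so Cramer's rule shows that $\det(a^sz_ja^{-s})_{j,s}\in J'$. Hence $\chi$ vanishes on all these determinants, and the $p$ characters $z\mapsto\chi(a^sza^{-s})$ are linearly dependent. Distinct characters are independent, so $\chi$ is fixed by $a$. Since $1+a+\cdots+a^{p-1}$ acts on $A$ as zero, $\chi^p=1$. This holds for two different primes $p$ dividing $d$, so $\chi=1$, as claimed.

The subgroup $A$ is normal in $\Gamma/\Pi_{i+1}$. The claim therefore shows that the kernel of $\Q[\Gamma/\Pi_{i+1}]\to\Q[\Gamma/\Pi_i]$ is nilpotent modulo the image of $J$. Applying this for each $i$, the kernel of $\Q[\Gamma]\to\Q[C]$ is nilpotent modulo $J$. The kernel in (3) is the sum of this ideal and $J$.
\qed

\begin{lemma} \label{block} \sl
There are positive integers $k$ and $M$, with $\eta=M\e\in R$, and a spin $4$-manifold $D$, obtained from $S^1\times B^3$ by surgeries in the interior, such that:

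{\rm (1)} $\pi_1(D)=\Gamma$, and the circle factor of $\partial D=S^1\times S^2$ represents $t$;

{\rm (2)} $\chi(D)=2k-2$;

{\rm (3)} there are classes $u_1,\ldots,u_k,v_1,\ldots,v_k\in\pi_2(D)$, trivial in $H_2(D;\Q)$, with
\[ \lambda(u_i,u_j)=\lambda(v_i,v_j)=0, \qquad \lambda(u_i,v_j)=\delta_{ij}\,\eta. \]
\end{lemma}

\noindent
{\em Proof.}
Choose a presentation of $\Gamma$ with $a+1$ generators, one of which is $t$, and with $b$ relators. Let $K$ be its $2$-complex, so that $\pi_2(K)\subset\Z[\Gamma]^b$ is the module of $2$-cycles in the universal cover. With coefficients in $\Q(\zeta)$ we have $H_0(K)=0$ and $\dim H_1(K)=1$. Hence $H_2(K;\Q(\zeta))\subset\Q(\zeta)^b$ has dimension $l=b-a+1$. Since $H_2(\Gamma;\Q(\zeta))=0$, this space is spanned by the image of $\pi_2(K)$. Thus there is an $l\times b$ matrix $A$, with rows in $\pi_2(K)$, whose image over $\Q(\zeta)$ has a right inverse.

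Lift this inverse to a matrix $B$ over $\Q[\Gamma]$, and write $AB=1-\theta$. By lemma \ref{group}(3), some power $\theta^s$ has entries in $J$. Replacing $B$ by $B(1+\theta+\cdots+\theta^{s-1})$, we may assume that $1-AB$ has entries in $J$. In other words,
\[ AB+\alpha(1-\e)\beta=1 \]
for an $l\times m$ matrix $\alpha$ and an $m\times l$ matrix $\beta$ over $\Q[\Gamma]$, with $m\geq1$. Set $k=l+m$ and
\[ A'=\begin{pmatrix}\e A&\e\alpha(1-\e)\\0&\e\cdot 1_m\end{pmatrix},\qquad
B'=\begin{pmatrix}B\e&0\\(1-\e)\beta\e&\e\cdot 1_m\end{pmatrix}. \]
Then $A'B'=\e\cdot1_k$, $\e A'=A'$ and $B'\e=B'$. Add $m$ trivial relators to the presentation, and let $K'$ be the new $2$-complex. The rows of $A'$ lie in $\Q\otimes\pi_2(K')$.

Define $D$ by surgery on $(S^1\times B^3)\,\sharp^a\,(S^1\times S^3)$ along disjoint circles representing the $b+m$ relators, with framings chosen so that $D$ is spin. Then (1) holds, and $\chi(D)=2(b+m-a)=2k-2$. The belt spheres $z_1,\ldots,z_{b+m}$ of the surgeries are disjoint, embedded and framed. There is a map $K'\to D$, inducing the identity on $\Gamma$, under which the $p$-th $2$-cell meets $z_p$ in one point and misses the other belt spheres. With suitable orientations and base paths, the intersection number of an element of $\pi_2(K')$ with $z_p$ is therefore its $p$-th coordinate.

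Let $u'_i\in\Q\otimes\pi_2(D)$ be the image of the $i$-th row of $A'$, and let $v'_j=\sum_p\overline{B'_{pj}}\,z_p$. Then $\lambda(u'_i,v'_j)=\delta_{ij}\e$ and $\lambda(v'_i,v'_j)=0$. The hermitian matrix $H_{ij}=\lambda(u'_i,u'_j)$ satisfies $\e H=H\e=H$. It follows that the classes
\[ u''_i=u'_i-\tfrac12\sum_jH_{ij}v'_j \]
satisfy $\lambda(u''_i,u''_j)=0$ and $\lambda(u''_i,v'_j)=\delta_{ij}\e$. The classes $u''_i$, $v'_j$ are fixed by $\e$, which has augmentation zero, so they vanish in $H_2(D;\Q)$. Multiplying them by a common denominator gives $u_i$ and $v_j$.
\qed

\medskip

Fix $D$, $k$ and $\eta$ from now on. Let $P$ be a finitely generated $R$-module with a hermitian form $\lambda$, such that each $\lambda(v,v)$ has the form $a+\bar a$ with $a\in R$. We say that $P$ is {\em $n$-large} if

\smallskip
(i) the matrix of $\lambda$ on a generating set of $P$ has rank at least $n$ modulo every maximal ideal of $R$, and

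(ii) at every non-primitive character, the induced complex hermitian form has a positive and a negative definite subspace of dimension $n$.
\smallskip

\noindent
No indefiniteness is required at the primitive characters. If $P$ is $n$-large, then the kernel of an epimorphism $P\to R$ is $(n-2)$-large, since it is a direct summand with complement $R$.

\begin{lemma} \label{arithmetic} \sl
If $P$ is $4N$-large, then it contains $N$ mutually orthogonal pairs $e_i,f_i$ such that
\[ \lambda(e_i,e_i)\in2\eta R,\qquad\lambda(e_i,f_i)=1, \]
and such that the $2N$ functionals $\lambda(\,\cdot\,,e_i)$, $\lambda(\,\cdot\,,f_i)$ define an epimorphism $P\to R^{2N}$.
\end{lemma}

\noindent
{\em Proof.}
It suffices to find one pair $e,f$ when $P$ is $4$-large. Indeed, its orthogonal complement in a $4N$-large module is $(4N-4)$-large, and the lemma follows by induction.

We begin with $e$. Dividing by the radical of $\lambda$, regard $P$ as a lattice in $V=\Q\otimes P=\bigoplus_{m\mid d}V_m$. Here $V_m$ is a non-singular hermitian space over the $m$-th cyclotomic field, and $V_1$ is a quadratic space over $\Q$. For $m<d$ the space $V_m$ has dimension at least $8$ and is indefinite at every real place, so it is isotropic by the Hasse--Minkowski theorem. Choose $e_0\in V$ whose components are all non-zero, and are isotropic for $m<d$. Consider the $\Q$-group
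\[ {\mathcal G}={\rm Spin}(V_1)\times\prod_{1<m<d,\ m\mid d}{\rm SU}(V_m)\times{\rm SL}(V_d). \]
It is semisimple and simply connected, and no $\Q$-simple factor has compact real points. By the strong approximation theorem \cite[Theorem 7.12]{PR}, ${\mathcal G}(\Q)$ is dense in the group of finite adelic points.

For a prime $\ell$, write $P_\ell=\Z_\ell\otimes P$ and $R_\ell=\Z_\ell[C]$. Let $O_\ell$ be the set of those $\gamma\in{\mathcal G}(\Q_\ell)$ for which $v=\gamma e_0$ satisfies
\begin{equation} \label{local}
v\in P_\ell,\qquad\lambda(P_\ell,v)=R_\ell,\qquad\lambda(v,v)\in2\eta R_\ell.
\end{equation}
On the orbit of $e_0$ we have $\lambda(v,v)\in\e\,\Q_\ell[C]$, and $2\eta R_\ell$ is open in this space. Hence $O_\ell$ is open. For almost all $\ell$ we have $\ell\nmid2dM$, the lattice $P_\ell$ is self-dual, and $e_0$ is a unimodular element of it. For these primes $O_\ell$ contains the stabilizer of $P_\ell$.

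We show that $O_\ell$ is non-empty for every $\ell$. Since $d$ is odd, an element $a\in R_\ell$ with $a+\bar a=0$ has the form $b-\bar b$. Thus $\lambda$ has a unique quadratic refinement with values in $R_\ell/\{b-\bar b\}$. Reduce modulo the Jacobson radical ${\mathfrak r}$ of $R_\ell$. The quotient ring is a product of finite fields, each preserved by the involution or interchanged with another. By (i) the reduced quadratic module has a non-singular part of rank at least $4$ over every factor, so it contains a hyperbolic plane. Lifting this plane gives $v,w\in P_\ell$ with
\[ \lambda(v,w)=1,\qquad\lambda(v,v)=a+\bar a,\qquad a\in{\mathfrak r}. \]
Write $\lambda(w,w)=b+\bar b$. Replacing $v$ by $v-aw$, and rescaling $w$ by a unit, replaces $a$ by $ab\bar a$. The iteration converges to an isotropic vector $v$ satisfying (\ref{local}).

This vector lies in the ${\mathcal G}(\Q_\ell)$-orbit of $e_0$. For $m<d$, Witt's theorem gives an isometry between the $m$-th components of $e_0$ and $v$. Its determinant and spinor norm can be corrected in the complement of a hyperbolic plane containing the component of $e_0$, since this complement has dimension at least $6$. For $m=d$ we use the transitivity of the special linear group on unimodular vectors. So $O_\ell\neq\emptyset$.

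Strong approximation now gives $\gamma\in{\mathcal G}(\Q)$ lying in every $O_\ell$. The vector $e=\gamma e_0$ belongs to $P$, and satisfies $\lambda(P,e)=R$ and $\lambda(e,e)\in2\eta R$.

It remains to choose $f$. Take $f_0$ with $\lambda(e,f_0)=1$, and let $P'=e^\perp$. Let $\phi$ be the restriction of $\lambda(\,\cdot\,,f_0)$ to $P'$, and let $\Lambda$ be the module of functionals $\lambda(\,\cdot\,,h)$ on $P'$, $h\in P'$. We need an epimorphism in $\phi+\Lambda$, for then $f=f_0+h$ has the required properties. Evaluating on generators of $P'$, view functionals as vectors over $R$. Since $P'$ is $2$-large, $\Lambda$ spans a space of dimension at least $2$ modulo every maximal ideal.

The ring $R$ is noetherian of dimension one. Hence vectors which are independent modulo some maximal ideal above each minimal prime are independent modulo almost all maximal ideals. By the Chinese remainder theorem we can therefore choose $\phi_1\in\phi+\Lambda$ which vanishes only modulo a finite set $S$ of maximal ideals. In the same way, choose $\psi\in\Lambda$ which is non-zero modulo each member of $S$, and is independent of $\phi_1$ outside a finite set $S'\supset S$. Let $a\in R$ be $1$ modulo the members of $S$, and $0$ modulo those of $S'\smallsetminus S$. Then $\phi_1+a\psi$ is non-zero modulo every maximal ideal, so it is an epimorphism.
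\qed

\bigskip

\noindent
{\em Proof of theorem} \ref{existence}.
Set $c=8k+2$ and $X_0=X\,\sharp^r\,(S^2\times S^2)$. The inequalities (\ref{bound}) hold for the class $x$ in $X_0$, so it is represented there by a simple surface $\Sigma$ of genus $g$. Let $E$ be its exterior, and let $P\subset\pi_2(E)$ be the submodule of even classes, which has index at most two. An even class $v$ is represented by a framed immersion, so $\lambda(v,v)=\mu(v)+\overline{\mu(v)}$.

\begin{proposition} \label{large} \sl
The module $P$ is $4rk$-large.
\end{proposition}

\noindent
{\em Proof.}
At any character of $C$, the form induced by $P$ is the twisted intersection form of $E$ with complex coefficients. For $t\mapsto\zeta^j$ with $0<j<d$ and $\gcd(j,d)>1$, its positive and negative indices are at least
\[ \tfrac12\,(b_2(X_0)+2g-|\sigma_j|)\geq\tfrac12(c+2)r\geq4rk. \]
At the trivial character, $H_2(E;\CC)$ maps onto the hyperplane $x^\perp\subset H_2(X_0;\CC)$. The indices are thus at least $\frac12(b_2(X_0)-|\sigma(X)|)-1\geq\frac12(c+2)r-1\geq4rk$. This proves (ii).

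Let $\m\subset R$ be a maximal ideal. The reduction of $\lambda$ modulo $\m$ factors through the intersection pairing of $H_2(E;R/\m)$ with $H_2(E;R/\overline{\m})$, whose kernel is the image of the homology of $\partial E$. We have
\[ \dim H_2(E;R/\m)\geq\chi(E)-1=b_2(X_0)+2g-1. \]
Also $\dim H_2(\partial E;R/\m)\leq2g+1$, by duality, since $\pi_1(\partial E)$ has $2g+1$ generators. So the pairing has rank at least $b_2(X_0)-2$. The image of $\pi_2(E)$ spans a subspace of $H_2(E;R/\m)$ of codimension $\dim H_2(C;R/\m)\leq1$, and the image of $P$ spans one of codimension at most $2$. The same holds for $\overline{\m}$. The rank in (i) is therefore at least $b_2(X_0)-6\geq(c+2)r-6\geq4rk$.
\qed

\medskip

Lemma \ref{arithmetic} provides $rk$ mutually orthogonal pairs $e_i,f_i\in P$. Divide them into $r$ blocks of $k$ pairs. Our next step is to enclose the blocks in disjoint pieces of $E$.

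Let $T_1,\ldots,T_r\cong S^1\times B^3$ be disjoint neighborhoods of circles in the interior of $E$ which represent $t$. If $X_0$ is spin, or if $x$ is characteristic, so that $E$ is spin, choose the parametrizations so that the spin structure on $\partial T_p$ agrees with the one on $\partial D$. These two cases exclude each other because $d$ is odd. The choice is possible since twisting the framing of the circle interchanges the two spin structures. Let $U=E\smallsetminus\bigcup{\rm int}\,T_p$. By general position $\pi_1(U)=C$, and the classes in $P$ are represented by spheres in $U$.

For each of the $2k$ classes $z$ in the $p$-th block, take a small disk in $U$ with boundary in $\partial T_p$, parallel to a disk in $\partial T_p$, and tube it to a sphere representing $z$. Disks from different blocks have zero intersection number. Within a block, change the boundary link by crossing changes in $\partial T_p$, and extend the disks by the track of this homotopy in a collar. A crossing change creates one double point, with any prescribed sign and any prescribed element of $C$. Thus we can make all intersection and self-intersection numbers of the disks vanish. Each component of the resulting link $L_p$ is null-homotopic in $\partial T_p$.

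By the last assertion of lemma \ref{arithmetic}, the entire collection of disks has even algebraic duals. The embedding theorem, for the group $C$, makes the disks disjoint and embedded. Adding their normal bundles to the $T_p$ gives disjoint submanifolds
\[ Z_p=T_p\cup_{L_p}2\text{-handles}\ \subset\ E,\qquad\pi_1(Z_p)=\Z. \]
The cores of the handles, capped off by the null-homotopies just used, represent the classes $e_i,f_i$ of the $p$-th block. These spheres lie in the union of the handles with a collar of $\partial T_p$ in $T_p$.

Now replace each $T_p$ by a copy of $D$. This changes $X_0$ into a closed manifold $X_1\supset\Sigma$, and it changes $Z_p$ into
\[ W_p=D\cup_{L_p}2\text{-handles},\qquad\pi_1(W_p)=\Gamma. \]
Since $X_0\smallsetminus\bigcup T_p$ is simply-connected and $t$ normally generates $\Gamma$, the manifold $X_1$ is simply-connected. The exterior $E_1$ of $\Sigma$ in $X_1$ has as fundamental group the free product of $r$ copies of $\Gamma$, amalgamated over $C$. In particular $H_1(E_1)=C$.

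Fix $p$, and number the pairs of its block by $i=1,\ldots,k$. The spheres $e_i,f_i$ survive in $W_p$ as even classes. Their intersection numbers there are obtained from those in $Z_p$ by the map $\Z[\Z]\to R\subset\Z[\Gamma]$, so they are the same elements of $R$ as in $E$. They are orthogonal to the classes $u_j,v_j$ of lemma \ref{block}, which can be kept away from the collar of $\partial D$. Write $\lambda(e_i,e_i)=2\eta b_i$ with $b_i\in R$. This element is self-conjugate, so it also equals $\eta(b_i+\bar b_i)$. Set
\[ y_i=u_i-b_iv_i,\qquad s_i=e_i+y_i\ \in\ \pi_2(W_p). \]
Then $\lambda(y_i,y_j)=-\delta_{ij}\,\eta\,(b_i+\bar b_i)$, and therefore
\[ \lambda(s_i,s_j)=0,\qquad\lambda(s_i,f_j)=\delta_{ij}. \]
The class $s_i$ is homologous to $e_i$ in $X_1$, and it is even because $D$ is spin. Represent it by a framed immersion. Then $\mu(s_i)+\overline{\mu(s_i)}=0$, which gives $\mu(s_i)=0$ since $W_p$ is oriented. The embedding theorem, now for the group $\Gamma$, yields disjoint embedded spheres in $W_p$ representing $s_1,\ldots,s_k$, with trivial normal bundles and with geometric duals.

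Surger these spheres in all the pieces $W_p$, and call the result $X_2$. It still contains $\Sigma$, and it is simply-connected because of the geometric duals. To finish, we identify $(X_2,[\Sigma])$ with $(X,x)$.

The manifold $X_2$ is obtained from $X$ by surgeries, so it has the same signature and the same Kirby--Siebenmann invariant. Moreover
\[ \chi(X_2)=\chi(X)+2r+r(2k-2)-2rk=\chi(X). \]
The classes $s_i,f_i$ span an even unimodular sublattice of $H_2(X_1)$, orthogonal to $[\Sigma]$, and its orthogonal complement is $H_2(X_2)$. Thus the parity of the form, the divisibility of $[\Sigma]$, and the property that $[\Sigma]$ is characteristic are the same for $X_2$ as for $X_1$. The divisibility is $|H_1(E_1)|=d$, and the square of $[\Sigma]$ is still $x\cdot x$.

A surface in $X_0$ can be moved off the $T_p$. Hence $X_1$ is odd if $X_0$ is odd, and $[\Sigma]$ is not characteristic in $X_1$ if $x$ is not characteristic. If $X_0$ is spin, then so is $X_1$, by the choice of parametrizations. If $x$ is characteristic, the same choice makes $E_1$ spin, so $w_2(X_1)$ is either zero or dual to $[\Sigma]$. It is not zero, since in this case $X_0$ is odd. So $X_2$ and $X$ have the same parity, and $[\Sigma]$ is characteristic exactly when $x$ is.

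The indefinite forms of $X_2$ and $X$ are therefore isometric. By a theorem of Wall \cite{W}, the isometries of a unimodular lattice whose rank exceeds the absolute value of its signature by at least $4$ act transitively on the primitive vectors of given square and type (characteristic or not). Since $d$ is odd, dividing by $d$ does not affect the type. So there is an isometry taking $[\Sigma]/d$ to $x/d$. By Freedman's classification \cite{F}, \cite[\S 10.1]{FQ}, it is induced by a homeomorphism $X_2\to X$. The image of $\Sigma$ is the required surface.
\qed

\bigskip

\noindent
{\em Proof of theorem} \ref{gap}.
Write $x\cdot x=d^2s$, and assume $|s|>|\sigma(X)|$. For $0<j<d$ we then have
\[ |\sigma_j|=\tfrac12\left(d^2-(d-2j)^2\right)|s|-{\rm sign}(s)\,\sigma(X). \]
The maximum $B$ of the $|\sigma_j|$ is attained at $j=(d\pm1)/2$. If $\gcd(j,d)>1$, then $|d-2j|\geq3$, so $|\sigma_j|\leq B-4|s|$. Note that $B\equiv b_2(X)$ mod $2$, and define $g$ by
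\[ b_2(X)+2g=B-2r. \]
The inequalities of theorem \ref{existence} hold provided that $b_2(X)\geq|\sigma(X)|+cr$ and $4|s|\geq(c+2)r$. If $g\geq 0$, the minimal genus of a simple surface representing $x$ is $g+r$. For large $|s|$ we have $g>0$, and this proves (a).

For (b), let $m=(c+2)r$, and let $X$ be the connected sum of $\frac12(d^2-1)m-r$ copies of $S^2\times S^2$. Let $x$ be the class $(d,dm)$ in the first summand. It has divisibility $d$, and it is not characteristic. Here $s=2m$ and $B=(d^2-1)m$, so $g=0$, and both provisos hold. Theorem \ref{existence} gives a sphere representing $x$, while (\ref{bound}) forces a simple surface to have genus at least $r$.
\qed

\end{document}
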